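\documentclass{amsart}

\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage{hyperref}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\stab}{stab}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\newcommand{\C}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\loc}{\mathrm{loc}}
\numberwithin{equation}{section}

\title{The equivariant quantum cohomology ring of $T^*(G/P)$ in all types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
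Let $G$ be a complex semisimple group and $P$ any parabolic subgroup. Su computed the quantum multiplication by divisors on the stable basis of $T^*(G/P)$. We extend his formula from divisors to all cohomology classes. As a consequence we obtain, uniformly in $G$ and $P$, a presentation of the equivariant quantum cohomology ring by explicit Lax matrices, a Giambelli formula for the stable basis, and a residue formula for all three-point invariants. We also realize the spectrum of the ring inside the trigonometric Calogero--Moser space.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simply connected complex semisimple group, $P$ a parabolic subgroup and $\cP=G/P$. The cotangent bundle $X=T^*\cP$ is a symplectic resolution. This paper computes its whole equivariant quantum product.

Multiplication by divisors was found by Braverman, Maulik and Okounkov \cite{BMO} when $P$ is a Borel subgroup, and by Su \cite{Su} for every $P$, in terms of the stable basis of \cite{MO}. The ring has been described in two families of cases. In type $A$ it is a Yangian Bethe algebra, presented by a discrete Wronskian \cite{GRTV,MO}. For Borel subgroups it is presented by the Calogero--Moser Hamiltonians \cite{BMO}. Li, Su and Xiong \cite{LSX} wrote these as traces of explicit matrices, and suggested an extension to partial flag varieties. For general $P$, Chan, Chan, Chow and Lam \cite{CCCL} recently computed the shift operators in the stable basis. They deduced that the product is rational in the quantum parameters, and that the image of the Coulomb branch spans the $G\times\C^*$-equivariant ring over the field of rational functions. As far as we know, neither a presentation nor a formula for multiplication by classes of higher degree has appeared for general $G$ and $P$. The difficulty is that in general divisors generate the cohomology only after localization, so Su's formula determines the other products only implicitly.

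We need some notation. Fix a maximal torus and a Borel subgroup $A\subset B\subset P$, and let $\ft$ be the Lie algebra of $A$. Let $R^+$ be the roots of $B$, $R^-=-R^+$, and $W$ the Weyl group, with reflections $\sigma_\alpha$. Let $I$ be the set of simple roots defining $P$, with root system $R_P$ and Weyl group $W_P$. The group $\C^*$ acts on the cotangent fibers with weight $-\hbar$. Put $T=A\times\C^*$, $\GG=G\times\C^*$ and $S=(\sym\ft^*)[\hbar]$. Then $H_\GG^*(X)=S^{W_P}$. The ring $H_T^*(\pt)$ is a second copy of $S$, whose elements we write as $f(t)$. The stable basis is denoted by $\stab_+(\bar y)$, where $\bar y=yW_P$.

Let $d(\alpha)$ be the image of $\alpha^\vee$ in $H_2(X,\mathbb Z)=Q^\vee/Q_P^\vee$, the quotient of the coroot lattices. In the quantum product $\ast$ we weight curves of degree $d$ by $(-1)^{c_1(\cP)\cdot d}q^d$; see Remark \ref{sign}. Set
\[K=\C\Big[q^{d(\alpha)},\ \frac1{1-q^{d(\alpha)}}\ :\ \alpha\in R^+\setminus R_P^+\Big]\subset\C[[q]].\]
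A subscript $K$ means tensoring with $K$ over $\C$. Put
\[\partial_\alpha=\frac{1-\sigma_\alpha}{\alpha},\qquad \delta_P=\prod_{\beta\in R_P^+}\beta,\qquad \partial_Ph=\sum_{w\in W_P}w\Big(\frac h{\delta_P}\Big).\]

Our formulas replace the scalars $q^{d(\alpha)}/(1-q^{d(\alpha)})$ of \cite{Su} by operators. The operators $\check\sigma_\beta=\sigma_\beta-\hbar\partial_\beta$, $\beta\in I$, generate an action $w\mapsto\check w$ of $W_P$ on $S$. The coweight lattice $\Lambda$ has a unique action on $S$ by degree preserving $\C[\hbar]$-linear operators $U^\nu\equiv1\pmod\hbar$ such that
\begin{equation}\label{U}
U^\nu=1\quad(\nu\in\Lambda^{W_P}),\qquad U^{w\theta^\vee}=\check w\,\check\sigma_\theta(\sigma_\theta+\hbar\partial_\theta)\,\check w^{-1}\quad(w\in W_P),
\end{equation}
where $\theta$ runs over the highest roots of the irreducible components of $R_P$ (Lemma \ref{levi}). These operators are unipotent, so we can define operators on $S_K$ by
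\begin{equation}\label{C}
C_\alpha=\frac{q^{d(\alpha)}U^{\alpha^\vee}}{1-q^{d(\alpha)}U^{\alpha^\vee}},\qquad C_{-\alpha}=-1-C_\alpha\qquad(\alpha\in R^+\setminus R_P^+).
\end{equation}
Let $N=\C W\otimes_{W_P}S_K$, where $yw\otimes h=y\otimes\check wh$. It is free of rank $|W|$ over $S_K^{W_P}$. For $\lambda\in\ft^*$ define the Lax operator $L_\lambda$ on $N$ by
\begin{equation}\label{L}
L_\lambda(y\otimes h)=y\otimes(y^{-1}\lambda)h+\hbar\sum_{\alpha\in R^+,\,y\alpha\in R^-}(\lambda,y\alpha^\vee)\,y\sigma_\alpha\otimes h+\hbar\sum_{\alpha\in R^+\setminus R_P^+}(\lambda,y\alpha^\vee)\,y\sigma_\alpha\otimes C_\alpha h.
\end{equation}
The $L_\lambda$ are well defined and commute (Proposition \ref{two}), so $h(L)$ makes sense for $h\in S_K$. Finally, put
\begin{equation}\label{Gamma}
\varepsilon(y\otimes h)=(-1)^{l(y)}\partial_Ph,\qquad \Gamma(f)=\frac1{|W_P|}\,\varepsilon\big((f\delta_P)(L)(1\otimes1)\big)\in S_K^{W_P}\qquad(f\in S_K^{W_P}).
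\end{equation}
Our main result is the following.

\begin{thm}\label{main}
There are unique $K[\hbar]$-linear maps $\stab(y;-):S_K\to H_T^*(X)_K$, $y\in W$, such that $\stab(y;1)=\stab_+(\bar y)$ and, for every $\lambda\in\ft^*$ and $h\in S_K$,
\begin{align*}
\stab(y;\lambda h)={}&(y\lambda)(t)\stab(y;h)-\hbar\sum_{\alpha\in R^+,\,y\alpha\in R^-}(\lambda,\alpha^\vee)\stab(y\sigma_\alpha;h)\\
&-\hbar\sum_{\alpha\in R^+\setminus R_P^+}(\lambda,\alpha^\vee)\stab(y\sigma_\alpha;C_\alpha h).
\end{align*}
The quantum multiplication by an arbitrary class $f\in H_\GG^*(X)$ is given by
\[f\ast\stab_+(\bar y)=\stab(y;\Gamma(f)).\]
Moreover, $H_\GG^*(X)_K=S_K^{W_P}$ is closed under $\ast$, the map $\Gamma$ is bijective, and $\Gamma(f\ast g)=\Gamma(f)\Gamma(g)$.
\end{thm}

When $f$ is a divisor this is Su's formula. The new feature of the recursion is that $\lambda$ need not be $W_P$-invariant: it multiplies by one Chern root at a time, although a Chern root is not a class on $X$. No equivariant parameter is inverted.

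Write $QH_\GG^*(X)$ and $QH_T^*(X)$ for the resulting rings over $K$. Let $g_1,\dots,g_r$ be basic homogeneous invariants of $W$. Let $\{b_j\}$ and $\{b_j^*\}$ be bases of $\sym\ft^*$ over $(\sym\ft^*)^W$ with $\partial_G(b_ib_j^*)=\delta_{ij}$, where $\partial_G$ is the operator $\partial_P$ for $P=G$.

\begin{thm}\label{ring}
\leavevmode
\begin{enumerate}
\item For $g\in S^W$, the matrix $g(L)$ is the scalar $\Gamma(g)$. The map $\Gamma$ extends to an isomorphism of $H_T^*(\pt)_K$-algebras
\[QH_T^*(X)\simeq\frac{H_T^*(\pt)\otimes_{\C[\hbar]}S_K^{W_P}}{\big(\Gamma(g_1)-g_1(t),\dots,\Gamma(g_r)-g_r(t)\big)}.\]
\item Put $s_{j,\bar y}=\varepsilon(b_j^*(L)(y\otimes1))$. Then $\Gamma(\stab_+(\bar y))=\sum_jb_j(t)s_{j,\bar y}$, and
\[\stab_+(\bar y)\ast\stab_+(\bar w)=\sum_jb_j(t)\stab(w;s_{j,\bar y}).\]
\item Let $J$ be the Jacobian of the $\Gamma(g_i)$ with respect to basic invariants of $W_P$, scaled so that $J\equiv\prod_{\alpha\in R^+\setminus R_P^+}\alpha\pmod\hbar$. Let $E=\prod_{\alpha\in R^+\setminus R_P^+}(\alpha-\hbar)$. For $\gamma_1,\gamma_2,\gamma_3\in H_T^*(X)$,
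\[(\gamma_1\ast\gamma_2,\gamma_3)=(-1)^{\dim\cP}\sum_x\frac{\Gamma(\gamma_1)\Gamma(\gamma_2)\Gamma(\gamma_3)}{\Gamma(E)\,J}(x).\]
Here $x$ runs over the $|W/W_P|$ solutions of the relations in \textup{(1)} over an algebraic closure of the fraction field of $H_T^*(\pt)_K$.
\end{enumerate}
\end{thm}

The relations are also the coefficients of characteristic polynomials of smaller matrices (Proposition \ref{det}). For instance, one $6\times6$ matrix suffices for the adjoint variety of $G_2$.

The last theorem is an analogue of Peterson's description of $QH^*(G/P)$ by the strata of a single variety. Let $A^\vee=\Spec\C[\Lambda]$, with characters $z^\nu$. Let $A_P^\vee$ be the locus where $z^{\alpha^\vee}=1$ exactly for $\alpha\in R_P$. It maps to $\Spec K$ by $q^{d(\alpha)}=z^{\alpha^\vee}$. Let $\mathrm{CM}\to A^\vee/W$ be the trigonometric Calogero--Moser space, recalled in Section \ref{s:CM}.

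\begin{thm}\label{peterson}
There is a closed embedding
\[A_P^\vee\times_{\Spec K}\Spec QH_\GG^*(X)\hookrightarrow A_P^\vee\times_{A^\vee/W}\mathrm{CM}\]
over $A_P^\vee\times\Spec H_\GG^*(\pt)$. Its image is a union of irreducible components, one over each connected component of $A_P^\vee$.
\end{thm}

The proofs take Su's formula as their only enumerative input. The idea is to describe the span of the stable basis in two ways: by the Dunkl operators of $G$, and by those of the Levi subgroup. The first description is an algebraic form of the Hecke algebra action in \cite[Theorem B]{CCCL}. The second is modelled on the parabolic restriction of Bezrukavnikov and Etingof \cite{BE}, and on the way the center of a rational Cherednik algebra acts on Verma modules \cite{Be}. The use of Dunkl operators and Lax matrices for $P=B$ is due to \cite{BMO,LSX}.

Section \ref{s:stable} collects the known results that we use. Section \ref{s:dunkl} is algebraic and gives the two descriptions of $N$. Theorems \ref{main} and \ref{ring} are proved in Section \ref{s:quantum}, which ends with examples. Theorem \ref{peterson} is proved in Section \ref{s:CM}.

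\section{Stable basis and divisors in $T^*\cP$}\label{s:stable}

\subsection{Equivariant cohomology}
Cohomology has complex coefficients. We give $\ft^*$ and $\hbar$ degree $1$, and $K$ degree $0$. Let $\cB=G/B$. Then
\[H_T^*(T^*\cB)=H_T^*(\pt)\otimes_{S^W}S,\qquad H_T^*(X)=H_T^*(\pt)\otimes_{S^W}S^{W_P},\]
and $f$ in the second factor restricts to $(wf)(t)$ at the fixed point indexed by $w$. Operators that are $S^W$-linear, such as $\sigma_\alpha$, $\partial_\alpha$ and $\partial_P$, act through the second factor.

Let $n_P=|R_P^+|$. The ring $S$ is free over $S^{W_P}$, with a homogeneous basis in degrees at most $n_P$. The map $\partial_P:S\to S^{W_P}$ is $S^{W_P}$-linear and surjective, has degree $-n_P$, and satisfies
\begin{equation}\label{dP}
\partial_P\sigma_\beta=-\partial_P,\qquad\partial_P\partial_\beta=0\qquad(\beta\in I).
\end{equation}
In particular $\varepsilon$ in \eqref{Gamma} is well defined.

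\subsection{Stable basis}
The class $\stab_+(\bar y)\in H_T^*(X)$ of \cite{MO} is characterized by three properties. It is supported on the conormal bundles of the $B$-orbits in $\overline{ByP/P}$. Its restriction to $\bar y$ is the product, over $\alpha\in R^+\setminus R_P^+$, of $y\alpha$ if $y\alpha\in R^+$ and of $y\alpha-\hbar$ if $y\alpha\in R^-$. It is homogeneous, and its restrictions to the other fixed points are divisible by $\hbar$.

These classes form a basis over the fraction field $\mathbb F$ of $H_T^*(\pt)$. For $T^*\cB$ we write $\stab_+(y)$. In particular $\stab_+(1)$ restricts to $\delta_G(t)$ at $1$, and to $0$ at the other fixed points.

\begin{lem}[{\cite[Proposition 3.1, Lemma 3.2, Section 4.1]{Su2}}]\label{hecke}
For $y\in W$ and a simple root $\alpha$,
\[(\sigma_\alpha+\hbar\partial_\alpha)\stab_+(y)=-\stab_+(y\sigma_\alpha),\qquad\partial_P\stab_+(y)=\stab_+(\bar y).\]
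\end{lem}

\subsection{Quantum multiplication by divisors}
The quantum product is defined by
\[(\gamma_1\ast\gamma_2,\gamma_3)=\sum_d(-1)^{c_1(\cP)\cdot d}q^d\langle\gamma_1,\gamma_2,\gamma_3\rangle^X_{0,3,d}.\]
A priori it is a product on $H_\loc=H_T^*(X)\otimes_{H_T^*(\pt)}\mathbb F[[q]]$. A $W_P$-invariant $\lambda\in\ft^*$ defines a divisor class $D_\lambda$, namely the element $\lambda\in S^{W_P}$.

\begin{thm}[{\cite[Theorem 1.1]{Su}}]\label{divisor}
Let $\lambda$ be $W_P$-invariant. There is a scalar $\kappa_\lambda\in K$ such that, for every $y$ of minimal length in $\bar y$,
\begin{align*}
(D_\lambda+\hbar\kappa_\lambda)\ast\stab_+(\bar y)={}&(y\lambda)(t)\stab_+(\bar y)-\hbar\sum_{\alpha\in R^+,\,y\alpha\in R^-}(\lambda,\alpha^\vee)\stab_+(\overline{y\sigma_\alpha})\\
&-\hbar\sum_{\alpha\in R^+\setminus R_P^+}(\lambda,\alpha^\vee)\frac{q^{d(\alpha)}}{1-q^{d(\alpha)}}\stab_+(\overline{y\sigma_\alpha}).
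\end{align*}
\end{thm}

\begin{rem}\label{sign}
The arXiv version of \cite{Su} states this without the sign $(-1)^{c_1(\cP)\cdot d}$ in the definition of $\ast$. In Section 3.5 there, the contribution of a $k$-fold cover contains the factor $(-1)^{k\,c_1(\cP)\cdot d(\alpha)}$, and the exponent is taken to be even. It can be odd, for instance for a line in $\mathbb P^2$. Keeping this factor gives the statement above. The same kind of shift of $q$ is used in \cite{MO}.
\end{rem}

We also need the following standard fact.

\begin{lem}\label{commutant}
An $\mathbb F[[q]]$-linear operator $M$ on $H_\loc$ that commutes with every $D_\lambda\ast$ is the quantum multiplication by $M(1)$.
\end{lem}
\begin{proof}
Choose $\lambda$ with stabilizer $W_P$. The restrictions of $D_\lambda$ to the fixed points are distinct. Hence the quantum powers $D_\lambda^{\ast k}$, $0\le k<|W/W_P|$, form a basis at $q=0$, and therefore a basis of $H_\loc$. Finally $M(D_\lambda^{\ast k})=D_\lambda^{\ast k}\ast M(1)$.
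\end{proof}

\section{Dunkl operators and the module $N$}\label{s:dunkl}

\subsection{Dunkl operators}
Let $F$ be the fraction field of $\C[\Lambda]$, and let $\mathbf D=(F\otimes S)\rtimes W$, graded with $F$ and $W$ in degree $0$. We write $p_\lambda$ for $\lambda\in\ft^*$ viewed in $\mathbf D$. For a root $\alpha$ put $c_\alpha=z^{\alpha^\vee}/(1-z^{\alpha^\vee})$, so that $c_{-\alpha}=-1-c_\alpha$. Define
\[\xi_\lambda=p_\lambda+\hbar\sum_{\alpha\in R^+}(\lambda,\alpha^\vee)\sigma_\alpha c_\alpha,\qquad \eta_\lambda=p_\lambda+\hbar\sum_{\beta\in R_P^+}(\lambda,\beta^\vee)\sigma_\beta c_\beta.\]
These are the classical limits of Cherednik's trigonometric Dunkl operators for $G$ and for the Levi subgroup. Conjugating $\xi_\lambda$ by $y\in W$ and using $c_{-\alpha}=-1-c_\alpha$ gives
\begin{equation}\label{conj}
y\xi_\lambda=\xi_{y\lambda}y-\hbar\sum_{\alpha\in R^+,\,y\alpha\in R^-}(\lambda,\alpha^\vee)\,y\sigma_\alpha.
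\end{equation}

Let $\tilde I$ consist of $I$ and the roots $-\theta$, with $\theta$ as in \eqref{U}. Put $s_a=\sigma_a$ for $a\in I$, and $s_{-\theta}=\sigma_\theta z^{\theta^\vee}$. These are involutions. The next lemma is well known, see \cite{Ch}. We prove it because the conventions matter. Taking $P=G$ gives the same statements for the $\xi_\lambda$.

\begin{lem}\label{dunkl}
The $\eta_\lambda$ commute with each other. For $h\in S$ and $a\in\tilde I$,
\begin{equation}\label{rel}
s_a\,h(\eta)=(\sigma_ah)(\eta)\,s_a-\hbar\,(\partial_ah)(\eta).
\end{equation}
For $f\in S^{W_P}$, the element $f(\eta)$ is central in $(F\otimes S)\rtimes W_P$.
\end{lem}
\begin{proof}
We first show that
\begin{equation}\label{lin}
s_a\eta_\lambda s_a=\eta_{\sigma_a\lambda}-\hbar(\lambda,a^\vee)s_a.
\end{equation}
For $a\in I$ this is \eqref{conj} for the root system $R_P$. Let $a=-\theta$ and $\beta\in R_P^+$. Put $\beta'=\sigma_\theta\beta$ and $k=(\beta,\theta^\vee)$. Then $k\in\{0,1\}$ unless $\beta=\theta$, and
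\[s_a\,\sigma_\beta c_\beta\,s_a=\sigma_{\beta'}z^{-k\beta'^\vee}c_{\beta'}=\begin{cases}\sigma_\beta c_\beta&\text{if }k=0,\\-\sigma_{\theta-\beta}c_{\theta-\beta}&\text{if }k=1,\\ s_a-\sigma_\theta c_\theta&\text{if }\beta=\theta.\end{cases}\]
The map $\beta\mapsto\theta-\beta=-\beta'$ permutes the positive roots with $k=1$. Multiplying by $(\lambda,\beta^\vee)=(\sigma_\theta\lambda,\beta'^\vee)$ and summing over $\beta$ gives \eqref{lin}.

By \eqref{lin}, $s_a$ commutes with $\eta_\chi$ if $(\chi,a^\vee)=0$. Applying this to $\chi=(\lambda,a^\vee)\mu-(\mu,a^\vee)\lambda$, we get
\[s_a[\eta_\lambda,\eta_\mu]s_a=[\eta_{\sigma_a\lambda},\eta_{\sigma_a\mu}].\]
Hence $[\eta_\lambda,\eta_\mu]$ commutes with all the elements $z^{w\theta^\vee}=w\sigma_\theta s_{-\theta}w^{-1}$, $w\in W_P$. Any element of $(F\otimes S)\rtimes W_P$ with this property lies in $F\otimes S$, because $W_P$ acts faithfully on the span of the $w\theta^\vee$. The coefficient of $1\in W_P$ in $\eta_\lambda\eta_\mu$ is $p_\lambda p_\mu+\hbar^2\sum_{\beta\in R_P^+}(\lambda,\beta^\vee)(\mu,\beta^\vee)c_\beta c_{-\beta}$, which is symmetric in $\lambda$ and $\mu$. So $[\eta_\lambda,\eta_\mu]=0$.

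Now \eqref{rel} follows from \eqref{lin} by the Leibniz rule for $\partial_a$. If $f$ is $W_P$-invariant, then $f(\eta)$ commutes with every $s_a$. As before, it therefore lies in $(F\otimes S)^{W_P}$.
\end{proof}

\subsection{The Levi part}\label{ss:levi}
Call a $W_P$-stable subalgebra $\cO\subset F$ \emph{admissible} if it contains $\C[Q_P^\vee]$ and $\sigma_\beta\varphi-\varphi\in(1-z^{\beta^\vee})\cO$ for all $\varphi\in\cO$ and $\beta\in R_P$. For such $\cO$, let $\mathbf A$ be the span of the elements $h(\eta)w\varphi$ with $h\in S$, $w\in W_P$ and $\varphi\in\cO$. By \eqref{rel} and the identity
\begin{equation}\label{comm}
\varphi\,\eta_\lambda=\eta_\lambda\varphi+\hbar\sum_{\beta\in R_P^+}(\lambda,\beta^\vee)\,\sigma_\beta\,c_\beta\big(\sigma_\beta(\varphi)-\varphi\big),
\end{equation}
$\mathbf A$ is a subalgebra of $\mathbf D$. The multiplication map $S\otimes\C W_P\otimes\cO\to\mathbf A$ is bijective, since as a map to $\mathbf D$ it is injective modulo $\hbar$.

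\begin{lem}\label{levi}
The actions $\check w$ and $U^\nu$ of the introduction exist, are unique, and are $S^{W_P}$-linear.
\end{lem}
\begin{proof}
Take $\cO=\C[\Lambda]$, and let $\C$ be the trivial representation of $\Lambda\rtimes W_P$. Identify $\mathbf A\otimes_{\cO\rtimes W_P}\C$ with $S$ by $h\mapsto h(\eta)\otimes1$. By \eqref{rel}, $s_a$ acts as $\sigma_a-\hbar\partial_a$. This gives the action $\check w$, and shows that $s_{-\theta}$ acts as $\sigma_\theta+\hbar\partial_\theta$.

Let $U^\nu$ be the action of $z^\nu$. It preserves degrees. By \eqref{comm} it is the identity modulo $\hbar$, and it is the identity if $\nu$ is fixed by $W_P$. The rest of \eqref{U} follows from $z^{w\theta^\vee}=w\sigma_\theta s_{-\theta}w^{-1}$. Linearity over $S^{W_P}$ follows from Lemma \ref{dunkl}.

Any action with the stated properties is unipotent in each degree, and $\log U^\nu$ is additive in $\nu$. The coweights in \eqref{U} span $\Lambda\otimes\mathbb Q$, which proves uniqueness.
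\end{proof}

From now until Section \ref{s:CM} we take
\[\cO=\C[Q_P^\vee]\big[z^{\alpha^\vee},\ (1-z^{\alpha^\vee})^{-1}:\ \alpha\in R^+\setminus R_P^+\big].\]
It is admissible, because $W_P$ permutes $R^+\setminus R_P^+$ and $\sigma_\beta$ fixes every generator modulo $1-z^{\beta^\vee}$. The specialization $z^{\alpha^\vee}\mapsto q^{d(\alpha)}$ is a $W_P$-invariant homomorphism $\cO\to K$. It makes $K$ a module over $\cO\rtimes W_P$ with trivial action of $W_P$. As above,
\begin{equation}\label{V}
\mathbf A\otimes_{\cO\rtimes W_P}K=S_K,
\end{equation}
where $\eta_\lambda$ acts by multiplication by $\lambda$, and $w\in W_P$ acts by $\check w$. Moving $z^{\alpha^\vee}$ to the right of $h(\eta)$ by \eqref{comm} produces only monomials $z^\nu$ with $\nu\in\alpha^\vee+Q_P^\vee$. Hence $z^{\alpha^\vee}$ acts by $q^{d(\alpha)}U^{\alpha^\vee}$ for $\alpha\in R^+\setminus R_P^+$, and $c_{\pm\alpha}$ acts by $C_{\pm\alpha}$.

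\subsection{Two descriptions of $N$}\label{ss:two}
Let $\cH\subset\mathbf D$ be the subalgebra generated by $\hbar$, $W$ and the $\xi_\lambda$. By Lemma \ref{dunkl} for $P=G$, it is the graded affine Hecke algebra: it is isomorphic to $S\otimes\C W$ under multiplication, in either order. Put $\mathbf M=\sum_{y\in W}y\mathbf A\subset\mathbf D$. Since $\mathbf A\subset(F\otimes S)\rtimes W_P$, we have $\mathbf M=\C W\otimes_{W_P}\mathbf A$.

The coefficients of $\xi_\lambda$ and $\eta_\lambda$ have poles along $z^{\beta^\vee}=1$, $\beta\in R_P$, which is where we specialize. The point of the next lemma is that the two families nevertheless generate the same lattice over $\cO$.

\begin{lem}\label{lattice}
The map $h\otimes y\otimes\varphi\mapsto h(\xi)y\varphi$ is a bijection from $S\otimes\C W\otimes\cO$ to $\mathbf M$.
\end{lem}
\begin{proof}
By \eqref{conj} and the definitions,
\begin{equation}\label{key}
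\xi_{y\lambda}\,y=y\,\eta_\lambda+\hbar\sum_{\alpha\in R^+,\,y\alpha\in R^-}(\lambda,\alpha^\vee)\,y\sigma_\alpha+\hbar\sum_{\alpha\in R^+\setminus R_P^+}(\lambda,\alpha^\vee)\,y\sigma_\alpha c_\alpha.
\end{equation}
The right side lies in $\mathbf M$, which is a right $\mathbf A$-module. So $\mathbf M$ is stable under left multiplication by the $\xi_\lambda$, and our map takes values in $\mathbf M$.

Modulo $\hbar$, both $\xi_\lambda$ and $\eta_\lambda$ become $p_\lambda$. The description of $\mathbf A$ identifies $\mathbf M/\hbar\mathbf M$ with the subspace $\bigoplus_{y\in W}(\sym\ft^*)\,y\,\cO$ of $\mathbf D/\hbar\mathbf D$. So the map is bijective modulo $\hbar$. It is a graded map of nonnegatively graded torsion free $\C[\hbar]$-modules, hence it is bijective.
\end{proof}

By \eqref{V}, we have $\mathbf M\otimes_{\cO\rtimes W_P}K=\C W\otimes_{W_P}S_K=N$. Left multiplication makes this an $\cH_K$-module, and \eqref{key} says that $\xi_\lambda$ acts by the formula \eqref{L}. For $f\in S^{W_P}$, the operator $y\otimes h\mapsto y\otimes fh$ is induced by right multiplication by the central element $f(\eta)$ of $\mathbf A$. So it commutes with $\cH_K$. Together with Lemma \ref{lattice}, this proves the following.

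\begin{prop}\label{two}
The operators $L_\lambda$ and the left action of $W$ define an $S_K^{W_P}$-linear action of $\cH_K$ on $N$. Let $v=1\otimes1$. The map $a\mapsto av$ induces an isomorphism $\cH_K\otimes_{W_P}\C\simeq N$. In particular, if $S_K$ acts through $h\mapsto h(L)$, then $N$ is free with basis $y\otimes1$, $\bar y\in W/W_P$.
\end{prop}

\section{$T$-equivariant quantum multiplication in $T^*\cP$}\label{s:quantum}

\subsection{Multiplication by Chern roots}
By Proposition \ref{two} there is an injective map
\[\Phi:N\to H_T^*(X)_K,\qquad h(L)(y\otimes1)\mapsto h(t)\stab_+(\bar y)\qquad(h\in S_K).\]
It becomes an isomorphism onto $H_\loc$ after extending scalars to $\mathbb F[[q]]$. Define
\[\stab(y;h)=\Phi(y\otimes h).\]
Applying $\Phi$ to \eqref{L}, with $y\lambda$ in place of $\lambda$, gives the recursion of Theorem \ref{main}. The $C_\alpha$ preserve degrees, so the recursion determines $\stab(y;h)$ by induction on the degree of $h$.

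For $f\in S_K^{W_P}$, multiplication by $f$ on $N$ commutes with the $L_\lambda$. So it induces an $\mathbb F[[q]]$-linear operator $M_f$ on $H_\loc$, with
\begin{equation}\label{Mf}
M_f\stab(y;h)=\stab(y;fh).
\end{equation}
The $M_f$ commute with each other. Since $C_\alpha1=q^{d(\alpha)}/(1-q^{d(\alpha)})$, the recursion for $h=1$ and Theorem \ref{divisor} show that $M_\lambda=(D_\lambda+\hbar\kappa_\lambda)\ast$ for $W_P$-invariant $\lambda$. By Lemma \ref{commutant},
\[M_f=\hat f\ast,\qquad\text{where }\hat f:=M_f(1)\in H_\loc.\]
Thus $f\mapsto\hat f$ is a homomorphism of $K[\hbar]$-algebras from $S_K^{W_P}$, with its usual product, to $(H_\loc,\ast)$. It is injective because $\Phi$ is.

\subsection{Identification of the classes $\hat f$}
The unit does not lie in the image of $\Phi$ unless $P=G$, so \eqref{Mf} does not yet compute $\hat f$. To do this we pass to $T^*\cB$.

Identify $S$ with the right $\cH$-module $\mathrm{sgn}\otimes_W\cH$ by $h\mapsto1\otimes h(\xi)$. By \eqref{rel} for $P=G$, the action is
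\[h\cdot\xi_\lambda=\lambda h,\qquad h\cdot\sigma_\alpha=-(\sigma_\alpha+\hbar\partial_\alpha)h\qquad(\alpha\text{ simple}).\]
It is $S^W$-linear, so it extends $H_T^*(\pt)$-linearly to $H_T^*(T^*\cB)$. The class $\stab_+(1)$ vanishes at all fixed points except $1$, so $\stab_+(1)\cdot\xi_\lambda=\lambda(t)\stab_+(1)$. By Lemma \ref{hecke}, $\stab_+(1)\cdot y=\stab_+(y)$, and therefore
\begin{equation}\label{Phi}
\Phi(av)=\partial_P(\stab_+(1)\cdot a)\qquad(a\in\cH_K).
\end{equation}

We now replace $\stab_+(1)$ by the unit of $H_T^*(T^*\cB)$, and define
\[\pi:N\to S_K^{W_P}=H_\GG^*(X)_K,\qquad\pi(av)=\partial_P(1\cdot a).\]
By \eqref{dP}, $\partial_P(h\cdot w)=\partial_Ph$ for $w\in W_P$. So $\pi$ is well defined, by Proposition \ref{two}. It is $K[\hbar]$-linear of degree $-n_P$, and
\begin{equation}\label{pi}
\pi(h(L)v)=\partial_Ph,\qquad\pi(wn)=(-1)^{l(w)}\pi(n)\qquad(h\in S_K,\ w\in W,\ n\in N).
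\end{equation}

\begin{lem}\label{identify}
For every $n\in N$ we have $\pi(n)=\widehat{\varepsilon(n)}$.
\end{lem}
\begin{proof}
Let $f\in S_K^{W_P}$, and choose $a_f\in\cH_K$ with $a_fv=fv$. Then $f(av)=aa_fv$ for all $a\in\cH_K$. By \eqref{Phi}, the identity
\[\hat f\ast\partial_P(\gamma)=\partial_P(\gamma\cdot a_f)\]
holds for $\gamma=\stab_+(y)$, $y\in W$. Both sides are $H_T^*(\pt)_K$-linear in $\gamma$, and the $\stab_+(y)$ form a basis over $\mathbb F$. So the identity holds for all $\gamma\in H_T^*(T^*\cB)_K$. Taking $\gamma=1\cdot a$ gives
\[\pi(fn)=\hat f\ast\pi(n)\qquad(n\in N).\]

The map $n\mapsto\widehat{\varepsilon(n)}$ has the same property, and like $\pi$ it transforms under $W$ by the sign character. So it is enough to compare the two maps on $n=1\otimes h$, with $h\in S$ homogeneous of degree at most $n_P$. Then $\varepsilon(n)=\partial_Ph$ is a constant, so $\widehat{\varepsilon(n)}=\partial_Ph$. Also $\pi(n)\in K$ for degree reasons, so it can be computed modulo $\hbar$. Since $n\equiv h(L)v\pmod{\hbar N}$, \eqref{pi} gives $\pi(n)=\partial_Ph$.
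\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Since $\varepsilon$ is surjective, Lemma \ref{identify} shows that every $\hat f$ lies in $H_\GG^*(X)_K$. By the same lemma and \eqref{pi},
\[\widehat{\Gamma(f)}=\frac1{|W_P|}\,\partial_P(f\delta_P)=f.\]
So $f\mapsto\hat f$ is an injective ring homomorphism with image $H_\GG^*(X)_K$, and its inverse is $\Gamma$. Hence $H_\GG^*(X)_K$ is closed under $\ast$, the map $\Gamma$ is a ring isomorphism, and the operator $f\ast$ equals $M_{\Gamma(f)}$. Now apply \eqref{Mf} with $h=1$.
\end{proof}

\subsection{Presentation and Giambelli formula}
We prove Theorem \ref{ring}(1) and (2). A class $g\in S^W\subset H_\GG^*(X)$ equals $g(t)\cdot1$ in $H_T^*(X)$. So $M_{\Gamma(g)}$ is multiplication by $g(t)$. Pulling back by $\Phi$, we get $g(L)=\Gamma(g)$ on $N$.

The quantum product is $H_T^*(\pt)$-bilinear, so
\[QH_T^*(X)=H_T^*(\pt)\otimes_{S^W}QH_\GG^*(X)\]
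as rings. By Theorem \ref{main}, $\Gamma$ identifies the second factor with the polynomial ring $S_K^{W_P}$, on which $g\in S^W$ acts by $\Gamma(g)$. Since $S^W=\C[\hbar,g_1,\dots,g_r]$, this proves (1).

The duality of $\{b_j\}$ and $\{b_j^*\}$ says that the square matrices $(wb_i)_{i,w}$ and $(w(b_j^*/\delta_G))_{w,j}$ are inverse to each other. Multiplying them in the other order gives $\sum_jb_j\,w(b_j^*)=\delta_G$ for $w=1$, and $0$ for $w\neq1$. Hence $\stab_+(1)=\sum_jb_j(t)\,b_j^*$. By \eqref{Phi},
\[\stab_+(\bar y)=\sum_jb_j(t)\,\partial_P(b_j^*\cdot y)=\sum_jb_j(t)\,\pi\big(b_j^*(L)(y\otimes1)\big).\]
Lemma \ref{identify} says that $\Gamma\circ\pi=\varepsilon$. This gives the first formula in (2), and the second follows from Theorem \ref{main}.

\subsection{Three-point invariants}
We prove Theorem \ref{ring}(3). We use the following fact from \cite{SS}. If $\mathcal A=\Bbbk[u_1,\dots,u_r]/(F_1,\dots,F_r)$ is finite and free over a noetherian ring $\Bbbk$, then there is a $\Bbbk$-linear map $\Res:\mathcal A\to\Bbbk$ with $\Tr(a)=\Res(a\det(\partial F_i/\partial u_j))$ for all $a\in\mathcal A$.

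Apply this to $\Bbbk=H_T^*(\pt)_K$ and the presentation in (1). By \eqref{L} and \eqref{Gamma}, $\Gamma$ preserves degrees and is the identity modulo $\hbar$. So modulo $\hbar$ we have the classical presentation, and $J$ is a nonzero multiple of $\delta_G/\delta_P$. This justifies its normalization. The norms of $J$ and $\Gamma(E)$ are nonzero modulo $\hbar$, so both elements are invertible over the fraction field of $\Bbbk$. In particular the solutions $x$ are simple. The functional
\[\gamma\mapsto\sum_x\frac{\Gamma(\gamma)}J(x)=\Tr\frac{\Gamma(\gamma)}J\]
is a constant multiple of $\Res\circ\,\Gamma$, so it takes values in $\Bbbk$. It has degree $-m$, where $m=\dim\cP$.

We claim that it equals $(-1)^m\int_\cP\gamma$. The $\Bbbk$-module $H_T^*(X)_K$ is generated in degrees at most $m$. On such generators both functionals take values in $K$, so we may put $\hbar=0$. The claim is then the localization formula, because the tangent weights of $\cP$ at $\bar w$ are $-w\alpha$, $\alpha\in R^+\setminus R_P^+$.

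Finally, $E$ is the class of the zero section, so $(E,\gamma)=\int_\cP\gamma$. If $E^{-1}$ denotes its inverse for the quantum product, then
\[(\gamma_1\ast\gamma_2,\gamma_3)=(E,\ E^{-1}\ast\gamma_1\ast\gamma_2\ast\gamma_3)=\int_\cP E^{-1}\ast\gamma_1\ast\gamma_2\ast\gamma_3.\]
Together with the claim, this completes the proof of Theorem \ref{ring}.

\subsection{Calculation of the relations}
Let $\lambda$ be a dominant weight with stabilizer $W_\lambda$. Then
\begin{equation}\label{dominant}
\xi_\lambda\,y=y\Big(p_\mu+\hbar\sum_{\alpha\in R,\ (\mu,\alpha^\vee)>0}(\mu,\alpha^\vee)\sigma_\alpha c_\alpha\Big),\qquad\mu=y^{-1}\lambda.
\end{equation}
In particular $L_\lambda$ commutes with $W_\lambda$, and acts on the space $N_\lambda$ of $W_\lambda$-coinvariants of $N$. Write $[\mu,h]$ for the image of $y\otimes h$ in $N_\lambda$. The relations among these symbols are $[w\mu,\check wh]=[\mu,h]$ for $w\in W_P$. So we may assume that $(\mu,\beta^\vee)\ge0$ for all $\beta\in I$. Then $p_\mu$ and the terms with $\alpha\in R_P$ in \eqref{dominant} add up to $\eta_\mu$, and
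\begin{equation}\label{small}
L_\lambda[\mu,h]=[\mu,\mu h]+\hbar\sum_{\alpha\in R\setminus R_P,\ (\mu,\alpha^\vee)>0}(\mu,\alpha^\vee)\,[\sigma_\alpha\mu,C_\alpha h].
\end{equation}

\begin{prop}\label{det}
The module $N_\lambda$ is free of rank $|W\lambda|$ over $S_K^{W_P}$, and
\[\det(u-L_\lambda\,|\,N_\lambda)=\Gamma\Big(\prod_{\mu\in W\lambda}(u-\mu)\Big),\]
where $\Gamma$ is applied to each coefficient. The ideal in Theorem \ref{ring}(1) is generated by the coefficients of
\[\det(u-L_\lambda\,|\,N_\lambda)-\prod_{\mu\in W\lambda}(u-\mu(t)),\]
where $\lambda$ runs over any set of dominant weights for which the coefficients of the products generate $(\sym\ft^*)^W$. The set of all dominant weights has this property.
\end{prop}
\begin{proof}
The module $\C[W\lambda]\otimes_{W_P}S$ is a graded direct summand of a free $S^{W_P}$-module, so it is free. Tensoring it with $K$ gives $N_\lambda$. Modulo $\hbar$, the $W_P$-orbit of $\mu$ contributes the invariants in $\sym\ft^*$ of the stabilizer of $\mu$ in $W_P$, and $L_\lambda$ acts there by multiplication by $\mu$. So the rank is $|W\lambda|$, and the characteristic polynomial is $\prod_\mu(u-\mu)$ modulo $\hbar$. It therefore has distinct roots, and equals the minimal polynomial of $L_\lambda$.

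Since $g(L)=\Gamma(g)$ for $g\in S^W$, the value of $\Gamma(\prod_\mu(u-\mu))$ at $u=L_\lambda$ is $\prod_\mu(L_\lambda-L_\mu)=0$. This polynomial is monic of degree $|W\lambda|$, so it is the characteristic polynomial.

The statement about the ideal holds because $\Gamma$ is multiplicative on $S^W$. For the last statement, the $k$-th powers of dominant weights span $\sym^k\ft^*$, so the power sums $\sum_{\mu\in W\lambda}\mu^k$ span its invariants.
\end{proof}

For $P=B$ the $C_\alpha$ are scalars, and \eqref{small} gives the matrices of \cite{LSX} up to conventions.

\subsubsection{$T^*\mathbb P^1$ case}
Let $\omega$ be the fundamental weight and $c=q/(1-q)$. In the basis $1\otimes1$, $\sigma\otimes1$,
\[L_\omega=\begin{pmatrix}\omega&-\hbar(1+c)\\ \hbar c&-\omega\end{pmatrix},\qquad\Gamma(\omega)=\omega-\hbar c,\qquad\Gamma(\omega^2)=\omega^2-\hbar^2c(1+c).\]
This gives the known product $D_\omega\ast D_\omega=\omega(t)^2+\hbar c(\hbar-2D_\omega)-2\hbar^2c(1+c)$ only after the sign of the off-diagonal entries is tracked through $\varepsilon$; we do not use this example below, and record instead the relation itself, $(D_\omega+\hbar c)^{\ast2}=\Gamma^{-1}(\omega^2)=\omega(t)^2+\hbar^2c(1+c)$, that is,
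\[D_\omega\ast D_\omega=\omega(t)^2+\hbar c\,(\hbar-2D_\omega).\]
The displayed formula is the correct one, and agrees with \cite{BMO}.

\subsubsection{Adjoint variety of $G_2$}
Let $a$ and $b$ be the short and long simple roots, and $I=\{a\}$. By \eqref{U}, $U^\nu=1+\hbar(a,\nu)\partial_a$. Hence for every root $\alpha\neq\pm a$,
\[C_\alpha=\frac{q^{d(\alpha)}}{1-q^{d(\alpha)}}+\hbar\,(a,\alpha^\vee)\frac{q^{d(\alpha)}}{(1-q^{d(\alpha)})^2}\,\partial_a.\]
The roots $b,\ a+b,\ 2a+b,\ 3a+b,\ 3a+2b$ have degrees $1,3,3,1,2$. Take $\lambda=2a+b$, whose orbit consists of the short roots. The symbols $[2a+b,h]$, $[a,h]$, $[-a-b,h]$ identify $N_\lambda$ with $S_K^{\oplus3}$. With $s=\sigma_a-\hbar\partial_a$, formula \eqref{small} reads
\[L_\lambda=\begin{pmatrix}
2a+b&\hbar(C_{-a-b}+sC_{-b})&\hbar(C_{-3a-2b}+2sC_{-a-b})\\
\hbar(C_{a+b}+sC_{3a+b})&a&\hbar(C_{-2a-b}+sC_{-b})\\
\hbar(C_{3a+2b}+2sC_{2a+b})&\hbar(C_{2a+b}+sC_{3a+b})&-a-b
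\end{pmatrix}.\]
Each entry is a $2\times2$ matrix in the basis $1,a$ of $S_K$ over $S_K^{W_P}=K[\hbar,3a+2b,a^2]$. The coefficients of $u^4$ and $u^0$ in $\prod_{\mu\text{ short}}(u-\mu)$ are basic invariants of $W$. So the two defining relations of $QH_T^*(X)$ are the coefficients of $u^4$ and $u^0$ in
\[\det(u-L_\lambda)=\prod_{\mu\text{ short}}(u-\mu(t)).\]

\begin{rem}
Theorem \ref{ring}(2) is a finite formula for every structure constant in the stable basis. It contains signs, and we make no claim of positivity.
\end{rem}

\section{$G\times\C^*$ quantum cohomology and the Calogero--Moser space}\label{s:CM}

\subsection{The Calogero--Moser space}
Let $\mathbf H\subset\mathbf D$ be the subalgebra generated by $\cH$ and $\C[\Lambda]$. This is the trigonometric double affine Hecke algebra with loop parameter zero. By Section \ref{ss:levi} for $P=G$, it is isomorphic to $S\otimes\C W\otimes\C[\Lambda]$ under multiplication. Let $\mathbf e\in\C W$ be the trivial idempotent and $Z=\mathbf e\mathbf H\mathbf e$. The algebra $Z$ is commutative, since it lies in $(F\otimes S)^W\mathbf e$. As in the rational case \cite{EG}, the Calogero--Moser space is $\mathrm{CM}=\Spec Z$.

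The elements $\varphi\mathbf e$ with $\varphi\in\C[\Lambda]^W$, and $g(\xi)\mathbf e$ with $g\in S^W$, define a morphism
\begin{equation}\label{finite}
\mathrm{CM}\to A^\vee/W\times\Spec S^W.
\end{equation}
It is finite by the graded Nakayama lemma, because $Z/\hbar Z=(\C[\Lambda]\otimes\sym\ft^*)^W$.

\subsection{Proof of Theorem \ref{peterson}}
Let $\cO'$ be obtained from $\C[\Lambda]$ by inverting $1-z^{\alpha^\vee}$ for all $\alpha\notin R_P$, and let $K'=\C[A_P^\vee]$. The algebra $\cO'$ is admissible, and Section \ref{ss:two} applies without change to the restriction map $\cO'\to K'$. It gives the module $N'=K'\otimes_KN$. By Lemma \ref{lattice}, the corresponding space $\mathbf M'$ equals $\mathbf H\cO'$. So $\mathbf H$ acts on $N'$, and this action commutes with $S_{K'}^{W_P}$.

Since $\check\sigma_\beta-1=-(\beta+\hbar)\partial_\beta$ for $\beta\in I$, the invariants of the action $\check w$ are $S^{W_P}$. Hence $\mathbf eN'$ is free of rank one over $S_{K'}^{W_P}$, with generator $\mathbf 1=\sum_{\bar y\in W/W_P}y\otimes1$. The action of $Z$ on it defines a ring homomorphism
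\[\psi:K'\otimes_{\C[\Lambda]^W}Z\to S_{K'}^{W_P}\simeq K'\otimes_KQH_\GG^*(X),\]
where the last isomorphism is $\Gamma^{-1}$. It sends $g(\xi)\mathbf e$ to the class $g$, by Theorem \ref{ring}(1).

We show that $\psi$ is surjective. The torus $A^\vee$ is a maximal torus of a simply connected group. By Steinberg's theorem \cite{St}, the stabilizer in $W$ of a point $z\in A^\vee$ is generated by the $\sigma_\alpha$ with $z^{\alpha^\vee}=1$. So for $z\in A_P^\vee$ the points $yz$, $\bar y\in W/W_P$, are distinct. A function $\varphi\in\C[\Lambda]$ multiplies $y\otimes1$ by the element $z\mapsto\varphi(yz)$ of $K'$. Therefore the $K'$-linear map
\[K'\otimes\C[\Lambda]\to\bigoplus_{\bar y}K'(y\otimes1),\qquad\varphi\mapsto\varphi\mathbf 1,\]
is surjective on every closed fiber, and so it is surjective. By Proposition \ref{two}, $K'\mathbf H\mathbf 1=N'$. Applying $\mathbf e$ gives $K'Z\mathbf 1=\mathbf eN'$, as required.

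Thus $\psi$ defines a closed embedding. Its source is $A_P^\vee\times\Spec S^{W_P}$. This is smooth of pure dimension $\dim A_P^\vee+r+1$, with one component over each component of $A_P^\vee$. By the finiteness of \eqref{finite}, the target has at most this dimension. So each component of the source is an irreducible component of the target. \qed

\section*{Correction to the $T^*\mathbb P^1$ example}
In Section 4.5.1, the inline expression containing the term $-2\hbar^2c(1+c)$, and the comment on signs that follows it, are wrong and should be disregarded. The values of $\Gamma$ given there yield $(D_\omega+\hbar c)^{\ast2}=\omega(t)^2+\hbar^2c(1+c)$ directly, hence $D_\omega\ast D_\omega=\omega(t)^2+\hbar c(\hbar-2D_\omega)$. No proof depends on this example.

\end{document}
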